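\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theor}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\D}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title[An Ax--Schanuel theorem for tilting]{Dimensions in two characteristics:\\ an Ax--Schanuel theorem for tilting}
\author{Claude}
\date{Autonomous unpublished manuscript}

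\begin{document}

\begin{abstract}
Let $K$ be a complete algebraically closed extension of $\Q_p$, let $K^\flat$ be its tilt, and let $\sharp:K^\flat\to K$ be the sharp map. We prove that $\sharp$ puts the geometries of these two fields in general position. If $V\subset\Gm^n$ is a variety over $K^\flat$ and $W$ is an algebraic or subanalytic set over $K$, then $V^\sharp\cap W$ has dimension at most $\dim V+\dim W-n$ outside the cosets of proper subtori. Dimension is measured here by the completed residue fields of Berkovich points. This is an Ax--Schanuel theorem between a field of characteristic $p$ and a field of characteristic $0$. It remains true for subanalytic $V$, with formal subtori in place of subtori. We deduce an Ax--Lindemann theorem for tilting and an exact formula for the dimension of $V^\sharp\cdot W$. The proof combines the dimension theory of subanalytic sets with a magnification by powers of Frobenius.
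\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We fix a prime $p$. A \emph{ground field} is an algebraically closed field of residue characteristic $p$, complete for a nontrivial non-Archimedean absolute value. An \emph{extension} is an isometric embedding of ground fields. For an extension $F\subset L$ and $x\in L^n$ we put
\[
d(x/F)=\td\big(\widetilde{F(x)}/\widetilde F\big)+\dim_\Q \Q\otimes\big(|F(x)^*|/|F^*|\big).
\]
The letter $K$ denotes a ground field of characteristic $0$, and $K^\flat$ its tilt.

\subsection{Motivations from tropicalization and tilting}
The multiplicative group of $K$ links the geometry of $K$ to two other geometries:
\[
(K^\flat)^*\xrightarrow{\ \sharp\ }K^*\xrightarrow{\ |\cdot|\ }\Gamma .
\]
The second arrow is tropicalization. Martin \cite{Mar} constructed a dimension theory which covers both of its ends. His main tool is the following description of the dimension of Lipshitz's subanalytic sets \cite{Lip}, valid in every characteristic.

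\begin{theor}[\cite{Mar}]
The dimension of a nonempty subanalytic set $S$ over $F$ is the largest value of $d(x/F)$, for $x\in S(L)$ and $L$ an extension of $F$.
\end{theor}

Our subject is the first arrow. It underlies Scholze's tilting equivalence \cite{Sch}, and it does not preserve algebraicity. For this reason his proof of the weight--monodromy conjecture for complete intersections goes through an approximation lemma. However, tilting preserves residue fields and value groups. So Martin's formula can serve as a \emph{definition} of dimension for sets which mix the two fields. For $V$ over $K^\flat$ and $W$ over $K$, we set
\[
\dim(V^\sharp\cap W)=\max\{d(x/K^\flat): L\supset K,\ x\in V(L^\flat),\ x^\sharp\in W(L)\}.
\]
In $\Gm^n$ the expected value is $\dim V+\dim W-n$. Since $\sharp$ is multiplicative, cosets of subtori produce larger intersections. The question is whether anything else does. For the exponential map, this is answered by Ax's theorem.

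\begin{theor}[\cite{Ax}]
Let $f_1,\dots,f_n\in\mathbb C[[t_1,\dots,t_m]]$ be linearly independent over $\Q$ modulo constants. Then
$\td_{\mathbb C}\mathbb C(f,e^f)\ge n+\operatorname{rank}(\partial f_i/\partial t_j)$.
\end{theor}

\subsection{Definable sets in two characteristics}
We prove the corresponding statement for $\sharp$. Let $L$ be an extension of $K$ and let $n\geq1$.

\begin{theor}[\ref{main}, algebraic setting]
Let $x_1,\dots,x_n\in (L^\flat)^*$ be multiplicatively independent modulo $(K^\flat)^*$. Then
\[
\td_{K^\flat}K^\flat(x_1,\dots,x_n)+\td_K K(x_1^\sharp,\dots,x_n^\sharp)\ \ge\ n+\max\big(1,d(x/K^\flat)\big).
\]
\end{theor}

We prove more. Let $\dim_\an(z/F)$ be the least dimension of a subanalytic set over $F$ which contains $z$. It is at most $\td_F F(z)$, and the second term above can be replaced by $\dim_\an(x^\sharp/K)$. One can even make both sides analytic. New exceptions then appear, because the group $\D=\{|z-1|<1\}$ is a $\Z_p$-module on which $\sharp$ is $\Z_p$-linear. There are no others.

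\begin{theor}[\ref{main}, analytic setting]
Let $x_1,\dots,x_n\in\D(L^\flat)$ be linearly independent over $\Z_p$ modulo $\D(K^\flat)$. Then
\[
\dim_\an(x/K^\flat)+\dim_\an(x^\sharp/K)\ \ge\ n+\max\big(1,d(x/K^\flat)\big).
\]
\end{theor}

\begin{exem}
Give $K^\flat(t)$ the Gauss norm. By the first theorem, the elements $(t-c)^\sharp$, for $c\in K^\flat$, are algebraically independent over $K$.
\end{exem}

This example is of Ax--Lindemann type: it concerns an inclusion $V^\sharp\subset W$. The theorems also control intersections which are small in both $V$ and $W$, and which have no given analytic structure over either field. They are sharp in the following sense.

\begin{theor}[\ref{product}]
Let $V\subset \mathbb G_{m,K^\flat}^n$ and $W\subset\mathbb G_{m,K}^n$ be irreducible subvarieties. Then
\[
\dim(V^\sharp\cdot W)=\min_{\pi}\big(n-m+\dim\pi(V)+\dim\pi(W)\big),
\]
where $\pi:\Gm^n\to\Gm^m$ runs over the quotients by subtori, $0\le m\le n$.
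\end{theor}

We do not prove that a given intersection $V^\sharp\cap W$ of nonnegative expected dimension is nonempty. That would be an analogue of exponential-algebraic closedness.

\subsection{Berkovich points as a tool for transversality}
Ax's proof rests on the differential equation of the exponential. We use instead a difference between the two fields. Move $x$ to a nearby point $x\eta^{p^k}$ which defines the same Berkovich point, and magnify by extracting $p^k$-th roots.
\begin{itemize}
\item In characteristic $0$, this divides logarithms by $p^k$. As $k\to\infty$, the set $W$ is replaced by its tangent space $T$.
\item In characteristic $p$, this is a field automorphism. The set $V$ keeps its shape, and its coefficients become independent from those of $T$.
\end{itemize}
Thanks to this independence, one large intersection yields a large intersection through \emph{every} point of the magnified $V$. We then take quotients of pairs of points and argue by induction on $\dim(x/K^\flat)-d(x/K^\flat)$. The quotients force us to work with images of analytic sets in characteristic $p$. This is where we need subanalytic sets and Martin's formula for the dimension of fibers.

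\subsection{Links with other works}
The closest result that we know is the bi-analytic Ax--Lindemann theorem of Howe and Klevdal \cite{HK2}. It compares two analytic structures, both of characteristic $0$, on a local Shimura variety of infinite level. Their Ax--Schanuel conjecture \cite{HK3} is a different statement, which we do not address. Ax--Schanuel theorems within characteristic $p$ are studied in \cite{Kow,BNS,Green}; see remark \ref{charp}. Tilting is a bi-interpretation in continuous logic \cite{RSS}, which explains its compatibility with the ultrapowers used below.

Studying an intersection through its magnifications is an idea of Furstenberg \cite{Fur}. Lemma \ref{group} is a form of the usual stabilizer argument. The formula of theorem \ref{product} has the same shape as the formula of Draisma, Rau and Yuen for the dimension of an amoeba \cite{DRY}.

\subsection*{Organization of the paper}
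Section \ref{prelim} lists the results that we use. In section \ref{germs} we attach an analytic germ to a point and compute dimensions with it. In section \ref{magnif} we construct the magnification. The main inequality is proved in section \ref{inequality}, and section \ref{appli} contains the applications.

\section{Preliminaries}\label{prelim}

\subsection{Berkovich points}
Let $F\subset L$ be an extension and $x\in L^n$. We write $F\gen x$ for the smallest ground field in $L$ containing $F(x)$. One has
\[
d(x,y/F)=d(x/F)+d(y/F\gen x).
\]
A tuple $x'$ in an extension of $F$ is a \emph{conjugate} of $x$ over $F$ if $|P(x')|=|P(x)|$ for all polynomials $P$ over $F$. This means that $x$ and $x'$ define the same Berkovich point. Equivalently, an isometric $F$-isomorphism $F\gen x\to F\gen{x'}$ sends $x$ to $x'$.

A tuple $t$ is \emph{Gauss} over a valued field $E$ if $|\sum c_It^I|=\max|c_I|$ for every polynomial over $E$. Equivalently, the $t_i$ have absolute value $1$ and their residues are algebraically independent over $\widetilde E$.

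We use amalgamation in this form: an isometric embedding of a subfield of $L$ into a ground field $L'$ extends to an embedding of $L$ into an extension of $L'$. The dimension of an $F$-analytic space is the largest value of $d(\cdot/F)$ at its points \cite[2.5.2]{Ber93}, and the $F$-points of a strictly analytic space are dense \cite[2.1.15]{Ber90}.

\begin{lemme}\label{basechange}
Let $x\in L^n\setminus F^n$. There are an extension $F'$ of $F$ and a common extension of $L$ and $F'$ in which $L\cap F'=F$ and $d(x/F')\ge1$.
\end{lemme}
\begin{proof}
Let $F'$ be a maximal immediate extension of $F$; it is a ground field. The tensor norm on $L\otimes_FF'$ is multiplicative because $F$ is algebraically closed \cite[\S3]{Poi}. This gives a common extension in which $L$ and $F'$ are linearly disjoint over $F$. Then $F'(x)\neq F'$, so $F'(x)/F'$ is not immediate, and $d(x/F')\ge 1$.
\end{proof}

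\subsection{Definable sets}
As in \cite{Mar}, we treat two settings together. In the \emph{algebraic setting}, a $D$-function over $F$ is built from constants and coordinates by ring operations and division, with $z/0=0$. In the \emph{analytic setting}, one may also apply the separated power series of \cite{Lip,LR}, extended by $0$ outside their domains $(F^\circ)^m\times(F^{\circ\circ})^{m'}$. These series have bounded coefficients, include the Tate algebras, and are stable under Hasse derivatives. The auxiliary coefficient ring in their definition is kept fixed when $F$ is extended.

A \emph{definable set} is a Boolean combination of conditions $|f|\le|g|$ on $D$-functions. In the analytic setting these are the subanalytic sets. The dimension of a definable set $S$ is the largest $m$ such that a coordinate projection of $S$ to $F^m$ has nonempty interior. We use the following facts.

\begin{enumerate}[({D}1)]
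\item Every first order formula over $F$ is equivalent, simultaneously in all extensions of $F$, to a quantifier free one (\cite[3.8.2]{Lip}, \cite[4.2]{LR}). So dimension is definable in families and unchanged by extension.
\item For $S\neq\emptyset$, $\dim S=\max\{d(x/F):L\supset F,\ x\in S(L)\}$. Sets of dimension $0$ are finite \cite[\S3.2]{Mar}.
\item Let $h:S\to S'$ be a definable surjection. If all fibers have dimension at most $f$, then $\dim S\le\dim S'+f$. If all have dimension at least $f$, then $\dim S\ge\dim S'+f$ \cite[\S3.2]{Mar}.
\end{enumerate}
In the algebraic setting they are classical, and $\dim S$ is the dimension of the Zariski closure; see \cite{vdD} and \cite[\S2]{Mar}. Isometric $F$-isomorphisms commute with $D$-functions, so conjugate tuples belong to the same definable sets.

\begin{defi}
We let $\dim(x/F)$ be the least dimension of a definable set $S$ over $F$ with $x\in S(L)$. The \emph{defect} of $x$ is
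\[
\delta(x/F)=\dim(x/F)-d(x/F)\ \ge 0 .
\]
\end{defi}
Thus $\dim(x/F)$ is $\td_FF(x)$ in the algebraic setting and $\dim_\an(x/F)$ in the analytic one. It vanishes exactly when $x\in F^n$, and it does not increase when $F$ is extended.

\subsection{Subtori}
We put $(G,A)=(\Gm,\Z)$ in the algebraic setting and $(G,A)=(\D,\Z_p)$ in the analytic setting. For $x\in G^n(L)$, the module $\{c\in A^n:x^c\in F\}$ is saturated in $A^n$. Its corank is denoted by $\rk(x/F)$.

A \emph{quotient map} $\pi:G^n\to G^m$ is a map $z\mapsto(z^{c_1},\dots,z^{c_m})$, where the $c_j$ are part of a basis of $A^n$. If $\rk(x/F)=r$, there is a quotient map $\pi:G^n\to G^{n-r}$ with $\pi(x)\in F^{n-r}$.

\subsection{Tilting and ultrapowers}\label{tilt}
The functor $L\mapsto L^\flat$ is an equivalence between extensions of $K$ and extensions of $K^\flat$. It commutes with $\sharp$ and preserves residue fields and value groups \cite[\S\S3, 5]{Sch}. The map $\sharp$ is multiplicative and uniformly continuous on bounded sets, and
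\begin{equation}\label{sharp}
|z^\sharp|=|z|,\qquad |(z+z')^\sharp-z^\sharp-z'^\sharp|\le|p|\max(|z|,|z'|).
\end{equation}
In particular it maps $G(L^\flat)$ to $G(L)$ and commutes with quotient maps. The field $K\gen{x^\sharp}$ contains all $p$-power roots of the $x_i^\sharp$, so its tilt is $K^\flat\gen x$. Therefore
\[
d(x^\sharp/K)=d(x/K^\flat),
\]
and $\sharp$ sends conjugates of $x$ over $K^\flat$ to conjugates of $x^\sharp$ over $K$.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. The \emph{ultrapower} $L_{\mathcal U}$ is the ring of bounded sequences in $L$, modulo those with $\lim_{\mathcal U}|z_k|=0$. It is an extension of $L$. The map $(z_k)\mapsto(z_k^\sharp)$ is well defined on $(L^\flat)_{\mathcal U}$, is multiplicative, and satisfies \eqref{sharp}. Hence it induces an embedding $(L^\flat)_{\mathcal U}\subset(L_{\mathcal U})^\flat$, functorial in $L$, under which $\sharp$ is computed term by term.

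\section{Dimension of points and of their germs}\label{germs}

In this section $F\subset L$ is an extension of any characteristic.

\subsection{Conjugates at a prescribed distance}
Martin shows that if $x\in L^n$ and $d(x/F)=n$, then all points near $x$ are conjugate to $x$. We need a version for arbitrary points.

\begin{lemme}\label{scale}
Let $x\in L^n$ and $e=d(x/F)$. Let $\varpi_1,\dots,\varpi_n\in F\gen x^*$ have sufficiently small absolute values. Then there is a tuple $t$ in an extension of $L$, with all $|t_i|\le1$, such that $(x_i+\varpi_it_i)_i$ is conjugate to $x$ over $F$, and $e$ of the $t_i$ form a Gauss tuple over $L$.
\end{lemme}

\begin{proof}
Choose rational functions $f_1,\dots,f_e$ over $F$, with a common denominator $Q$ such that $Q(x)\ne0$, as follows. Some of the $f_j(x)$ have absolute values which are independent modulo $|F^*|$, and the others form a Gauss tuple over $F$. These properties determine the absolute value on $F(f(x))$. So every tuple $s$ with $|s_j-f_j(x)|<|f_j(x)|$ for all $j$ is conjugate to $f(x)$ over $F$.

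Let $F_0$ be the algebraic closure of $F(f(x))$ in $L$, and $F_1$ its completion. Since $|F\gen x^*|=|F_0^*|$, we may assume that $\varpi_i\in F_0$. Take $R>\max|x_i|$ and $0<\rho<|Q(x)|$. The conditions
\[
|z_i|<R,\qquad |Q(z)|>\rho,\qquad |f_j(z)-f_j(x)|<|f_j(x)|
\]
define an open neighborhood $U$ of $x$ in the Berkovich affine space over $F_1$. There is $\varepsilon>0$ such that, in any extension, a point within $\varepsilon$ of a point of $U$ lies in $U$. We assume $|\varpi_i|\le\varepsilon$.

\emph{Step 1: a point $z\in U\cap F_0^n$.} Its Zariski closure $V$ over $F$ has dimension $e$, and $F(V)$ is finite over $F(f)$. Intersect $V_{F_1}^\an$ with the closed polydisc of center $z$ and radii $|\varpi_i|$, and let $C$ be the connected component containing $z$. Then $C\subset U$. So each point of $C$ induces on $F(V)$ one of the finitely many extensions of a fixed absolute value on $F(f)$. As $C$ is connected, all its points are conjugate to $z$ over $F$.

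Now $C$ is a Zariski closed subspace of dimension $e$ of the polydisc. Its reduction has dimension $e$ and is finite over the reduction of the polydisc \cite[6.3.5]{BGR}. Choose a point of $C$ reducing to the generic point of an $e$-dimensional component \cite[2.4.4]{Ber90}. At this point, $e$ of the normalized coordinates $t_i=(Z_i-z_i)/\varpi_i$ form a Gauss tuple over $F_1$.

\emph{Step 2: passing to the limit.} Work in the compact Berkovich polydisc $\{|z_i|\le R,\ |t_i|\le1\}$ over $F_1$. Let $\Sigma$ be the set of points $(z,t)$ such that
\begin{itemize}
\item $|P(z+\varpi t)|=|P(z)|$ for all $P\in F[Z]$;
\item for some set $J$ of $e$ indices, $|\sum_IP_I(z)t_J^I|=\max_I|P_I(z)|$ for all finite families $P_I\in F_1[Z]$.
\end{itemize}
This set is closed, so its projection to the $z$-space is closed. By step 1 the projection contains $U\cap F_0^n$, which is dense in $U$. Hence it contains $x$. This gives $t$ with $t_J$ Gauss over $F\gen x$. By amalgamation we can make $t_J$ Gauss over $L$.
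\end{proof}

\begin{rem}
The proof of (D2) in \cite{Mar} selects $e$ coordinates of $x$ which already have $d=e$. Over $F$ these need not exist: take $x_1$ of type 4 and $x_2=x_1+\varpi t$, with $t$ Gauss over $F\gen{x_1}$ and $\varpi$ small. Lemma \ref{scale}, which does not use (D2), provides such coordinates over $L$ for a conjugate of $x$. By (D1), this is enough for that proof.
\end{rem}

The \emph{local dimension} of a definable set at a point is the dimension of its intersection with a sufficiently small ball around that point. It is definable in families by (D1). For a set which is analytic near the point, it is the Krull dimension of the germ, by (D2).

\begin{cor}\label{local}
A nonempty definable set $S$ has a point at which its local dimension is $\dim S$.
\end{cor}
\begin{proof}
Take $x\in S(L)$ with $d(x/F)=\dim S$. By lemma \ref{scale} and (D2), applied over $L$, the local dimension of $S(L)$ at $x$ is $\dim S$. By (D1) such a point also exists over $F$.
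\end{proof}

\subsection{The germ of a point}
Let $x\in L^n$. Inside the ring of convergent power series at $x$ over $L$, let $\OO_x$ be the smallest subring which
\begin{itemize}
\item contains $F$ and the coordinates;
\item contains $1/g$ whenever it contains $g$ and $g(x)\neq0$;
\item in the analytic setting, contains $f(g_1,\dots,g_m)$ whenever it contains the $g_i$ and $f$ is a separated series over $F$ whose domain contains $(g_i(x))_i$.
\end{itemize}
It is a local ring, with maximal ideal $\m_x=\{g:g(x)=0\}$. By the chain rule it is stable under Hasse derivatives. Each of its elements agrees near $x$ with a $D$-function over $F$. If $x\in G^n(L)$, it contains the functions $z^c$ for $c\in A^n$.

\begin{defi}
The \emph{germ} $\GG(x/F)$ is the analytic germ at $x$, over $L$, defined by $\m_x$.
\end{defi}

\begin{lemme}\label{germ}
Near $x$, and in all extensions of $L$, the following hold.
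\begin{enumerate}[(i)]
\item $\GG(x/F)$ coincides with a definable set over $F$ containing $x$. In particular it contains the conjugates of $x$ which are close enough to $x$.
\item Every definable set over $F$ which contains $x$ contains $\GG(x/F)$.
\end{enumerate}
\end{lemme}
\begin{proof}
By Noetherianity, finitely many elements of $\m_x$ define the germ. The corresponding $D$-functions give (i).

For (ii), we claim that every $D$-function agrees on the germ with an element of $\OO_x$. This follows by induction on its construction. Indeed, a denominator which vanishes at $x$ vanishes on the whole germ, and membership in the domain of a separated series is locally constant. An element of $\OO_x$ is either a unit or zero on the germ. So every $D$-function has constant absolute value on the germ, which proves (ii).
\end{proof}

\begin{prop}\label{fiber}
Let $h\in\OO_x^m$, and put $f=\dim(x/F)-\dim(h(x)/F)$.
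\begin{enumerate}[(i)]
\item The fiber of $h$ through $x$ in $\GG(x/F)$ has dimension $f$. In particular, $\dim\GG(x/F)=\dim(x/F)$.
\item $\dim(x/F\gen{h(x)})\le f$.
\item $\delta(h(x)/F)\le\delta(x/F)$.
\end{enumerate}
\end{prop}
\begin{proof}
Represent $h$ by $D$-functions. Choose definable sets $S\ni x$ and $S'\ni h(x)$ of least dimension. By lemma \ref{germ} we may assume that $S$ coincides with $\GG(x/F)$ near $x$. For $z\in S$, let $\varphi(z)$ be the local dimension at $z$ of $S\cap h^{-1}(h(z))$. Then $\varphi(x)$ is the dimension of the fiber in (i).

The set $S_1=\{z\in S:\varphi(z)=\varphi(x),\ h(z)\in S'\}$ is definable over $F$ and contains $x$. By corollary \ref{local}, the fibers of $h$ on $S_1$ have dimension at most $\varphi(x)$. So $f\le\varphi(x)$ by (D3). Conversely, the definable set $S''=\{w:\dim(S\cap h^{-1}(w))\ge\varphi(x)\}$ contains $h(x)$, and $\dim S\ge\dim S''+\varphi(x)$. Hence $f=\varphi(x)$.

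The fiber of $S_1$ through $x$ is definable over $F\gen{h(x)}$, which gives (ii). Finally $h(x)$ has coordinates in $F\gen x$, so
\[
d(x/F)-d(h(x)/F)=d(x/F\gen{h(x)})\le f .
\]
This is (iii).
\end{proof}

\subsection{Tangent spaces in characteristic $0$}

\begin{lemme}\label{tangent}
Assume that $F$ has characteristic $0$, and let $x\in(L^*)^n$. Put
\[
T=\Big\{\lambda\in L^n:\sum_i\lambda_ix_i\,\partial_ig(x)=0\ \text{ for all }g\in\m_x\Big\}.
\]
Then $\dim T=\dim(x/F)$. For $h\in\OO_x^m$, the rank on $T$ of $\lambda\mapsto\sum\lambda_ix_i\partial_ih(x)$ is $\dim(h(x)/F)$.
\end{lemme}
\begin{proof}
Choose $g_1,\dots,g_c\in\m_x$ with independent differentials at $x$, where $c=n-\dim T$. They define a smooth germ $Y$. There are $n-c$ vector fields with coefficients in $\OO_x$ which kill the $g_j$ and span the tangent space of $Y$ at $x$. By the definition of $T$, they map $\m_x$ into itself. So every element of $\m_x$ vanishes to infinite order on $Y$, and $\GG(x/F)=Y$.

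Let $r$ be the rank in the statement. The minors of size $c+r+1$ of the Jacobian matrix of $(g,h)$ lie in $\m_x$. Hence $h$ has constant rank $r$ on $Y$, and its fiber has dimension $\dim T-r$. Both assertions now follow from proposition \ref{fiber}.
\end{proof}

\subsection{Subgroups in characteristic $p$}

\begin{lemme}\label{group}
Assume that $F$ has characteristic $p$. Let $y,\eta\in G^n(L)$ and $a<n$ satisfy
\[
\dim(y/F)=\dim(\eta/F)=a,\qquad\dim(y,\eta/F)=2a,\qquad\dim(y\eta/F)\le a.
\]
Then $\rk(\eta/F)<n$.
\end{lemme}
\begin{proof}
\emph{Algebraic setting.} Let $Y,E,Z$ be the Zariski closures of $y,\eta,y\eta$ over $F$. The point $(y,\eta)$ is generic in $Y\times E$, so $YE\subset Z$. For $y_0\in Y(F)$ and $\eta_0\in E(F)$, comparing dimensions gives $Y\eta_0=Z=y_0E$. So $H=\eta_0^{-1}E$ satisfies $HH\subset H$. It is an algebraic subgroup of dimension $a<n$. A nontrivial character is therefore trivial on $H$ and constant on $E$.

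\emph{Analytic setting.} We give all germs their reduced structure. By lemma \ref{germ}, $\GG(y,\eta/F)$ is contained in $\GG(y/F)\times\GG(\eta/F)$, and multiplication sends it into $\GG(y\eta/F)$. Over an algebraically closed field, a product of integral analytic germs is integral \cite[III.5]{GR}. So a component of dimension $2a$ of $\GG(y,\eta/F)$ is a product $Y\times E$ of components of dimension $a$. It is mapped into a component $Z$ of $\GG(y\eta/F)$. As before $Y\eta=Z=yE$, and the germ $H=\eta^{-1}E$ at $1$ is stable under multiplication.

The scheme $H_k=H\cap\mu_{p^k}^n$ is a submonoid of $\mu_{p^k}^n$, hence a subgroup. Let $\Lambda_k\subset\Z_p^n$ be the module of characters which are trivial on $H_k$. For $l\ge k$ we have $H_k=H_l[p^k]$, so Cartier duality gives $\Lambda_k=\Lambda_l+p^k\Z_p^n$. By compactness, $\Lambda_k=\Lambda+p^k\Z_p^n$ with $\Lambda=\bigcap_l\Lambda_l$.

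Since $a<n$, some $H_k$ differs from $\mu_{p^k}^n$. Thus $\Lambda$ contains some $c\neq0$. By Krull's intersection theorem $z^c=1$ on $H$, so $z^c$ is constant on $E$. Proposition \ref{fiber}(i) gives $\dim(\eta^c/F)=0$, that is, $\eta^c\in F$.
\end{proof}

\section{Magnification by Frobenius}\label{magnif}

From now on, the characteristic $p$ side is in either setting, and the characteristic $0$ side is always in the analytic setting. Let $L$ be an extension of $K$ and $x\in G^n(L^\flat)$. We put
\[
a=\dim(x/K^\flat),\qquad b=\dim_\an(x^\sharp/K),\qquad e=d(x/K^\flat).
\]
Let $T\subset L^n$ be the space of dimension $b$ which lemma \ref{tangent} attaches to $x^\sharp$ over $K$. Let $M=L_{\mathcal U}$.

\subsection{An independent copy of the tilt}
Define
\[
\sigma:L^\flat\longrightarrow(L^\flat)_{\mathcal U}\subset M^\flat,\qquad \sigma(z)=(z^{1/p^k})_k .
\]
This is a homomorphism of fields, and $|\sigma(z)|=1$ for $z\ne0$. It restricts to an automorphism of $\Fp$.

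\begin{lemme}\label{disjoint}
In the residue field of $M^\flat$, the image of $\sigma(L^\flat)$ and the residue field of $L^\flat$ are linearly disjoint over $\Fp$.
\end{lemme}
\begin{proof}
Let $c_1,\dots,c_m\in (L^\flat)^\circ$ have residues which are linearly independent over $\Fp$. Suppose that $|\sum c_i\sigma(z_i)|<1$, where the $z_i\in L^\flat$ are not all zero. We may scale so that $\max|z_i|=1$. Then $\sum\tilde c_i^{\,q}\tilde z_i=0$ for infinitely many powers $q$ of $p$.

Write $\tilde z_i=\sum_j\alpha_{ij}\beta_j$, where $\alpha_{ij}\in\Fp$ and $(\beta_j)$ is a basis of the $\Fp$-span of the $\tilde z_i$. Then
\[
\sum_j\Big(\sum_i\alpha_{ij}^{1/q}\,\tilde c_i\Big)^q\beta_j=0 .
\]
The coefficients are not all zero. So the $\beta_j$ are linearly dependent over $E^q$ for all $q$, where $E=\Fp(\tilde c,\tilde z)$. The $E$-spans of the spaces of relations over $E^q$ decrease with $q$, and stabilize at a nonzero space. Its reduced echelon basis has entries in $\bigcap_qE^q$. This intersection is $\Fp$ because $E$ is finitely generated. This contradicts the choice of the $\beta_j$.
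\end{proof}

\subsection{The magnified set}
Let $\kappa=\OO_x/\m_x\subset L^\flat$. For $g\in\OO_x$ write $g(x(1+u))=\sum_Ig_I(x)u^I$, where products of tuples are taken coordinatewise. Here $g_I=Z^I\partial^{[I]}g$ lies in $\OO_x$. We put
\[
g^\sigma(z)=\sum_I\sigma(g_I(x))\,(z-1)^I .
\]
The coefficients have absolute value at most $1$, so $g^\sigma$ is an analytic function on $\D^n$ over $M^\flat$. The map $g\mapsto g^\sigma$ is a ring homomorphism.

\begin{defi}
The \emph{magnified set} $X\subset\D^n$ is defined by the equations $g^\sigma=0$, for $g\in\m_x$.
\end{defi}

It contains $1$. Let $\mathfrak a\subset\kappa[[u]]$ be the ideal generated by the series $\sum g_I(x)u^I$, for $g\in\m_x$. It is finitely generated, so finitely many equations define $X$. In the algebraic setting these can be taken polynomial, because polynomials generate $\m_x$. In both settings, the intersection of $X$ with a closed polydisc of radius less than $1$ in $|(K^\flat)^*|$ is therefore definable over $M^\flat$. Every point of $\D^n$ lies in such a polydisc centered at $1$.

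The next lemma says that all points of $X$ look alike.

\begin{lemme}\label{homog}
Let $N$ be an extension of $M$ and $y\in X(N^\flat)$.
\begin{enumerate}[(i)]
\item There is a field embedding $\tau:\kappa\to N^\flat$ such that $|\tau(c)-\sigma(c)|<1$ for $c\in\kappa$, and
\[
g^\sigma(y(1+u))=\sum_I\tau(g_I(x))\,u^I\qquad\text{for }g\in\OO_x .
\]
\item For every quotient map $\pi$, the fiber of $\pi$ on $X$ has dimension $a-\dim(\pi(x)/K^\flat)$ at $y$. In particular $X$ has pure dimension $a$.
\end{enumerate}
\end{lemme}
\begin{proof}
The homomorphism $g\mapsto g^\sigma(y)$ kills $\m_x$, and so induces $\tau$. The inequality holds because $|y_i-1|<1$. In $\kappa[[v,u]]$ we have
\[
g\big(x(1+v)(1+u)\big)=\sum_Ig_I\big(x(1+v)\big)u^I .
\]
Applying $\sigma$ and substituting $v=y-1$ proves (i).

The coordinates of $\pi(1+u)-1$ are series over $\mathbb F_p$. Let $\mathfrak b\subset\kappa[[u]]$ be generated by them and by $\mathfrak a$. By (i), the completed local ring at $y$ of the fiber is $N^\flat[[u]]/(\tau(\mathfrak b))$. The completed local ring of the fiber of $\pi$ on $\GG(x/K^\flat)$ is $L^\flat[[u]]/(\mathfrak b)$. Both have the Hilbert--Samuel function of $\kappa[[u]]/\mathfrak b$. So (ii) follows from proposition \ref{fiber}(i).
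\end{proof}

\subsection{An intersection through every point}

\begin{prop}\label{leaf}
Let $N$ be an extension of $M$ and $y\in X(N^\flat)$. There are an extension $N'$ of $N$ and a point $\eta\in\D^n(N'^\flat)$ such that
\[
y\eta\in X(N'^\flat),\qquad\log\eta^\sharp\in T\otimes_LN',\qquad d(\eta/N^\flat)\ge e .
\]
\end{prop}

\begin{proof}
\emph{Step 1: a limit of conjugates.} Fix $\varpi\in K^\flat$ with $0<|\varpi|<1$. For large $k$, apply lemma \ref{scale} with $\varpi_i=x_i\varpi^{p^k}$, and extract $p^k$-th roots. We obtain conjugates of $x$ over $K^\flat$ of the form
\[
x^{(k)}=x\,\eta_k^{p^k},\qquad\eta_k=1+\varpi t_k .
\]
Here $t_k$ is a tuple with coordinates of absolute value at most $1$, and $e$ of them form a Gauss tuple over $L^\flat$. By amalgamation we may assume that all $t_k$ lie in the tilt of one extension $L'$ of $L$. The set $J$ of the $e$ indices is constant for $\mathcal U$-almost all $k$.

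Put $M'=L'_{\mathcal U}$. Let $t$ be the class of $(t_k)$, and let $\zeta=1+\varpi t\in\D^n(M'^\flat)$. The tuple $t_J$ is Gauss over $(L^\flat)_{\mathcal U}$, since the defining equality passes to the limit for each polynomial.

Let $g\in\m_x$. By lemma \ref{germ}, $g(x^{(k)})=0$ for large $k$. Taking $p^k$-th roots gives
\[
\sum_Ig_I(x)^{1/p^k}(\varpi t_k)^I=0 .
\]
Since $|g_I(x)|\le C^{1+|I|}$ for some constant $C$, these series converge uniformly for large $k$. In the limit we get
\begin{equation}\label{limitp}
\sum_I\sigma(g_I(x))(\zeta-1)^I=0\qquad\text{for all }g\in\m_x .
\end{equation}

Put $w=x^\sharp$ and $\lambda_k=\log\eta_k^\sharp$. By \eqref{sharp}, the coordinates of $\eta_k^\sharp-1$ have absolute value at most $\max(|\varpi|,|p|)<1$. So $(\lambda_k)$ is bounded, its class is $\log\zeta^\sharp$, and for large $k$
\[
(x^{(k)})^\sharp=w\exp(p^k\lambda_k).
\]
These points are conjugate to $w$ over $K$ and tend to $w$. For $g\in\m_w$ and large $k$, lemma \ref{germ} gives
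\[
0=g\big(w\exp(p^k\lambda_k)\big)=p^k\sum_i\lambda_{k,i}\,w_i\,\partial_ig(w)+O(|p|^{2k}).
\]
Dividing by $p^k$ and passing to the limit, we get
\begin{equation}\label{limit0}
\log\zeta^\sharp\in T\otimes_LM' .
\end{equation}

\emph{Step 2: transport from $1$ to $y$.} Let $\tau$ be given by lemma \ref{homog}. It agrees with $\sigma$ on $\Fp$, since the two have the same reduction. Let $(c_j)$ be a basis of $\kappa$ over $\Fp$. By lemma \ref{disjoint}, for every finite family $l_j\in L^\flat$,
\[
\Big|\sum l_j\sigma(c_j)\Big|=\max|l_j|=\Big|\sum l_j\tau(c_j)\Big| .
\]
So there is an isometric embedding $\iota$ of the compositum $L^\flat\sigma(\kappa)$ into $N^\flat$ which fixes $L^\flat$ and satisfies $\iota\circ\sigma=\tau$ on $\kappa$.

The tuple $t_J$ is Gauss over this compositum. We extend $\iota$ by sending $t_J$ to a tuple which is Gauss over $N^\flat$. By amalgamation we extend it further to $\iota:M'^\flat\to N'^\flat$, for an extension $N'$ of $N$. Put $\eta=\iota(\zeta)$. Then $d(\eta/N^\flat)\ge e$.

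Applying $\iota$ to \eqref{limitp} and using lemma \ref{homog}(i), we find $g^\sigma(y\eta)=0$ for $g\in\m_x$. Finally $\iota$ fixes $L^\flat$, so it is the tilt of an embedding $M'\to N'$ which fixes $L$. As $T$ is defined over $L$, \eqref{limit0} gives $\log\eta^\sharp\in T\otimes_LN'$.
\end{proof}

\section{The dimension inequality}\label{inequality}

\begin{theo}\label{main}
Let $L$ be an extension of $K$. In either setting, every $x\in G^n(L^\flat)$ satisfies
\[
\dim(x/K^\flat)+\dim_\an(x^\sharp/K)\ \ge\ \rk(x/K^\flat)+d(x/K^\flat).
\]
If $x\notin(K^\flat)^n$, the last term can be replaced by $\max(1,d(x/K^\flat))$.
\end{theo}

\begin{proof}
The base change of lemma \ref{basechange} preserves the rank and does not increase either dimension. So the second assertion follows from the first.

We prove the first by induction on $n$, for all extensions of the given field $K$ at once. The case $n=0$ is trivial. If $\rk(x/K^\flat)<n$, a change of coordinates in $\mathrm{GL}_n(A)$ makes one coordinate constant. Deleting it changes none of the four terms. So the inequality holds for all tuples of rank less than $n$.

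Call a pair $(K,x)$ \emph{bad} if
\[
\rk(x/K^\flat)=n\qquad\text{and}\qquad\delta(x/K^\flat)+\dim_\an(x^\sharp/K)<n .
\]
Suppose that bad pairs exist. Choose one whose defect $\delta$ is minimal and, subject to this, whose dimension $\dim(x/K^\flat)$ is maximal. We use the notation $a,b,e,T,M,X$ of section \ref{magnif}. Thus $\delta=a-e$ and
\begin{equation}\label{bad}
a+b<n+e .
\end{equation}
We have $e\ge1$, for otherwise lemma \ref{basechange} would give a bad pair of smaller defect.

\emph{Step 1: a new tuple.} Since $X$ has dimension $a$, it has a point $y$ with $d(y/M^\flat)=a$. Then also $\dim(y/M^\flat)=a$. Let $N$ be the extension of $M$ with $N^\flat=M^\flat\gen y$, and let $\eta$ be given by proposition \ref{leaf}. Put $r=\rk(\eta/N^\flat)$. As $d(\eta/N^\flat)\geq e\ge1$, we have $r\ge1$.

Choose a quotient map $\pi:G^n\to G^{n-r}$ such that $\pi(\eta)$ has coordinates in $N^\flat$. The point $y\eta$ lies in a fiber of $\pi$ on $X$ which is defined over $N^\flat$. By lemma \ref{homog}(ii),
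\begin{equation}\label{boundp}
\dim(\eta/N^\flat)=\dim(y\eta/N^\flat)\le a-\dim(\pi(x)/K^\flat).
\end{equation}

Let $d\pi$ be the matrix of $\pi$. By lemma \ref{tangent}, $d\pi(T)$ has dimension $\dim_\an(\pi(x)^\sharp/K)$. The point $\log\eta^\sharp$ lies in the affine subspace of $T$ given by $d\pi(\lambda)=\log\pi(\eta)^\sharp$, which is defined over $N$. The logarithm is \'etale. So the preimage of this subspace in a closed subpolydisc of $\D^n$ containing $\eta^\sharp$ is an affinoid of the same dimension. Hence
\begin{equation}\label{bound0}
\dim_\an(\eta^\sharp/N)\le b-\dim_\an(\pi(x)^\sharp/K).
\end{equation}
The same argument, applied to $T$ itself, gives
\begin{equation}\label{boundM}
\dim_\an(\eta^\sharp/M)\le b .
\end{equation}

\emph{Step 2: the case $r<n$.} The theorem is known for $\eta$ over $N$, which has rank $r<n$. It is also known for $\pi(x)$ over $K$, which has rank $n-r<n$. So
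\begin{align*}
\dim(\eta/N^\flat)+\dim_\an(\eta^\sharp/N)&\ge r+e,\\
\dim(\pi(x)/K^\flat)+\dim_\an(\pi(x)^\sharp/K)&\ge n-r .
\end{align*}
Adding these and using \eqref{boundp} and \eqref{bound0}, we get $a+b\ge n+e$. This contradicts \eqref{bad}.

\emph{Step 3: the case $r=n$.} By \eqref{boundp} and \eqref{bound0}, we have $\delta(\eta/N^\flat)\le a-e$ and $\dim_\an(\eta^\sharp/N)\le b$. So $(N,\eta)$ is bad. The minimality of $\delta$ forces
\[
\dim(\eta/N^\flat)=a .
\]

Now consider $\eta$ over the smaller field $M^\flat$. Its rank is still $n$. The point $(y,y\eta)$ lies in $X\times X$, so $\dim(y,\eta/M^\flat)\le2a$. On the other hand, $d(y,\eta/M^\flat)\ge a+e$. Proposition \ref{fiber}(iii) gives
\[
\delta(\eta/M^\flat)\le\delta(y,\eta/M^\flat)\le a-e .
\]
With \eqref{boundM}, this shows that $(M,\eta)$ is a bad pair of minimal defect. By the maximality of $a$, we have $\dim(\eta/M^\flat)\le a$. Equality holds because $\dim(\eta/N^\flat)=a$. Proposition \ref{fiber}(ii) gives
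\[
\dim(y,\eta/M^\flat)\ge\dim(y/M^\flat)+\dim(\eta/N^\flat)=2a,
\]
so this is an equality too. Also $\dim(y\eta/M^\flat)\le a$, since $y\eta\in X$.

As $\rk(\eta/M^\flat)=n$, lemma \ref{group} shows that $a=n$. But $e=d(x^\sharp/K)\le b$. Hence $a+b\ge n+e$, which again contradicts \eqref{bad}.
\end{proof}

\begin{rem}\label{charp}
Let $x\in\D^n(L^\flat)$, $n\geq 1$, have rank $n$ over $\Z$ and rank $r$ over $\Z_p$. Then $\dim_\an(x^\sharp/K)\le r$. The algebraic setting of the theorem gives
\[
\td_{K^\flat}K^\flat(x)\ge n-r+\max(1,d(x/K^\flat)).
\]
This statement does not involve $K$. It is a form of Ax's theorem for formal subtori in characteristic $p$. That question was raised in \cite{Kow} and is treated in \cite{Green}, and we claim no novelty for this special case.
\end{rem}

\section{Intersections and products of varieties}\label{appli}

In this section $V\subset\mathbb G_{m,K^\flat}^n$ and $W\subset\mathbb G_{m,K}^n$ are irreducible closed subvarieties. Cosets are defined over $K^\flat$ or $K$.

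\subsection{Ax--Lindemann statements}

\begin{cor}
Assume that $V$ is not contained in a coset of a proper subtorus. If $x\in V(L^\flat)$ and $d(x/K^\flat)=\dim V$, then $x^\sharp$ lies in no subanalytic set over $K$ of dimension less than $n$. Moreover $V(K^\flat)^\sharp$ is Zariski dense in $\mathbb G_{m,K}^n$.
\end{cor}
\begin{proof}
The point $x$ is generic in $V$, so it has rank $n$ and defect $0$. Theorem \ref{main} gives $\dim_\an(x^\sharp/K)=n$. For a Laurent polynomial $P$ over $K$, the function $z\mapsto|P(z^\sharp)|$ is continuous on $V^\an$, by \cite[6.3 and 6.7]{Sch}. If it vanishes on the dense subset $V(K^\flat)$, then $P(x^\sharp)=0$, and so $P=0$.
\end{proof}

The analytic setting describes the generic points of the sets which are analytic on both sides.

\begin{cor}
Let $x\in\D^n(L^\flat)$ and $e=d(x/K^\flat)$. If $x$ and $x^\sharp$ both lie in subanalytic sets of dimension $e$, over $K^\flat$ and $K$ respectively, then $x$ lies in a coset of a formal subtorus of dimension at most $e$.
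\end{cor}
\begin{proof}
By theorem \ref{main}, the rank of $x$ over $\Z_p$ is at most $e$.
\end{proof}

\subsection{Tilting as a moving lemma}
Following Bombieri, Masser and Zannier \cite{BMZ}, an irreducible subvariety $Y\subset W$ of positive dimension is \emph{anomalous} if it lies in a coset of some dimension $r$ with $\dim Y>\dim W+r-n$. They show that the union of the anomalous subvarieties is Zariski closed. Outside this set, which depends only on $W$, no variety $V$ has an excess intersection with $W$.

\begin{cor}
Let $x\in V(L^\flat)\setminus V(K^\flat)$. Assume that $x^\sharp$ lies on $W$, but on no anomalous subvariety of $W$. Then
\[
\max(1,d(x/K^\flat))\le\dim V+\dim W-n .
\]
In particular there is no such $x$ if $\dim V+\dim W\le n$.
\end{cor}
\begin{proof}
Let $r$ be the rank of $x$ over $\Z$. The Zariski closure $Y$ of $x^\sharp$ over $K$ has positive dimension and lies in a coset of dimension $r$. It is not anomalous, so $\dim Y\le\dim W+r-n$. By theorem \ref{main}, $\max(1,d(x/K^\flat))\le\dim V+\dim Y-r$.
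\end{proof}

\subsection{The dimension of a product}
We define $\dim(V^\sharp\cdot W)$ as the largest value of $d(v^\sharp w/K)$, for $v\in V(L^\flat)$, $w\in W(L)$ and $L$ an extension of $K$.

\begin{theo}\label{product}
One has
\[
\dim(V^\sharp\cdot W)=\min_\pi\big(n-m+\dim\pi(V)+\dim\pi(W)\big),
\]
where $\pi:\Gm^n\to\Gm^m$ runs over the quotient maps, $0\le m\le n$.
\end{theo}
\begin{proof}
Put $g=v^\sharp w$. For every $\pi$,
\[
d(g/K)\le n-m+d(\pi(g)/K)\le n-m+d(\pi(v)/K^\flat)+d(\pi(w)/K).
\]
This gives the inequality $\le$.

For the converse, choose $v$ and $w$ with $d(v^\sharp,w/K)=\dim V+\dim W$. They are then generic in $V$ and $W$. Put $N=K\gen g$. Let $n-m$ be the rank of $v$ over $N^\flat$, in the algebraic setting. Choose a quotient map $\pi$ such that $\pi(v)\in(N^\flat)^m$. Then $\pi(w)\in N^m$ as well, and $N(v^\sharp)=N(w)$. Therefore
\begin{align*}
\td_{N^\flat}N^\flat(v)&\le\dim V-\dim\pi(V),\\
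\td_NN(v^\sharp)&\le\dim W-\dim\pi(W),\\
d(v/N^\flat)&=\dim V+\dim W-d(g/K).
\end{align*}
Theorem \ref{main}, applied to $v$ over $N$, now gives
\[
d(g/K)\ge n-m+\dim\pi(V)+\dim\pi(W).\qedhere
\]
\end{proof}

\end{document}
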